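\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\theoremstyle{definition}
\newtheorem{nn}{}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Heat kernels, Toeplitz determinants and the corner logarithm\\ in the entanglement entropy of the massless harmonic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The massless harmonic lattice is the system of quantum oscillators whose potential energy is the quadratic form of a discrete Laplacian. We study the entanglement entropy of a large polygon in its two-dimensional ground state. Casini and Huerta predicted that the area law is corrected by a logarithm, to which each corner contributes a universal function of its angle. We prove this for all lattice polygons, for the von Neumann entropy and for every R\'enyi entropy of finite index greater than $1/2$. We also obtain the constant term, with an error that decays like a power. The corner function is the same for all finite range discretizations. It is determined by a heat coefficient of a twisted Laplacian in three dimensions, and for the von Neumann entropy it is strictly convex and vanishes only at the angle $\pi$. The proof carries the heat kernel analysis of Chinta, Jorgenson and Karlsson from discrete tori over to block Toeplitz determinants with a singular symbol.
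\end{abstract}

\section{Introduction}

\begin{nn}
Our question can be posed in terms of two explicit matrices. Let $\Delta$ be the combinatorial Laplacian on $\Z^2$, with symbol $\lambda(k)=4-2\cos k_1-2\cos k_2$. For a finite set $A\subset\Z^2$, form
$$
(\Delta^{\pm1/2})_A=\Big(\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\lambda(k)^{\pm1/2}e^{ik\cdot(y-y')}dk\Big)_{y,y'\in A}.
$$
The eigenvalues of $(\Delta^{-1/2})_A(\Delta^{1/2})_A$ are of the form $\nu_j^2$ with $\nu_j\ge1$. For $0<\alpha<\infty$, set
\begin{equation}\label{entropy}
S_\alpha(A)=\sum_j\Phi_\alpha(\nu_j),\qquad
\Phi_\alpha(\nu)=\frac1{\alpha-1}\log\Big[\Big(\frac{\nu+1}2\Big)^\alpha-\Big(\frac{\nu-1}2\Big)^\alpha\Big],
\end{equation}
with the limiting value $\Phi_1(\nu)=\frac{\nu+1}2\log\frac{\nu+1}2-\frac{\nu-1}2\log\frac{\nu-1}2$. How does $S_\alpha(A)$ behave when $A$ fills a polygon dilated by a large factor $L$?

The interest of (\ref{entropy}) comes from physics. In the ground state of the oscillators with Hamiltonian $\frac12\sum p_y^2+\frac12\ip{\phi,\Delta\phi}$, the number $S_1(A)$ is the von Neumann entropy of the sites in $A$, and $S_\alpha(A)$ is their R\'enyi entropy. This is the kind of model in which Bombelli, Koul, Lee and Sorkin \cite{BKLS} and Srednicki \cite{Sr} discovered that entanglement grows like the size of the boundary. The coefficient in this area law depends on the lattice. Casini and Huerta \cite{CH} predicted that the next term does not: it should be $-\sum_v a_\alpha(\beta_v)\log L$, where the $\beta_v$ are the angles of the polygon and $a_\alpha$ is computed in the continuum field theory. Corner coefficients have become a standard invariant of quantum critical points in two dimensions; see \cite{FM,BMW}.
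\end{nn}

\begin{nn}\label{setting}
\textbf{Summary of the main results.} To give universality a meaning we allow a general discretization. Let $\Lambda\subset\R^2$ be a lattice of covolume one. Let $\Delta$ be a convolution operator on $\Lambda$ with a real, even, finitely supported kernel. Assume that its symbol $\lambda$ is positive away from the origin of the dual torus and that
$$
\lambda(k)=|k|^2+O(|k|^4).
$$
Any positive definite Hessian can be brought to this form by a linear change of coordinates and a multiplication of $\Delta$ by a constant. Neither operation affects (\ref{entropy}).

A \emph{polygon} is a compact region $P$ bounded by finitely many disjoint simple closed polygonal curves. It need not be convex, connected or simply connected. At a vertex $v$ it has an interior angle $\beta_v\in(0,2\pi)$ and agrees locally with $v+W_v$, where $W_v$ is a closed wedge with apex $0$. For a positive integer $L$, put $A_L=\Lambda\cap LP$.

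\medskip\noindent
\textbf{Main Theorem.} \emph{For each $\alpha>1/2$ there are $\eta>0$, a function $a_\alpha$ on $(0,2\pi)$ and a function $Z_\alpha$ on congruence classes of polygons, all independent of $\Lambda$ and $\Delta$, with the following property. If $P$ has its vertices in $\Lambda$, then}
\begin{equation}\label{main}
S_\alpha(A_L)=b\,L-\sum_v a_\alpha(\beta_v)\log L+K+Z_\alpha(P)+O(L^{-\eta})\qquad\textit{as }L\to\infty.
\end{equation}
\emph{Given $\Lambda$, $\Delta$ and $\alpha$, the constant $b$ depends only on the sides of $P$, and $K$ depends only on the list of wedges $W_v$.}

\medskip
The quantities $a_\alpha$ and $Z_\alpha$ are convergent integrals built from the Laplacian of $\R^2$; see (\ref{defs}). Our second result shows that the logarithm is really present, and that its coefficient is the one from field theory. Consider the Laplacian in $\R^3$ on functions that are multiplied by $e^{2\pi i\omega}$ on passing through a planar polygon. Let $\tilde\kappa_\omega(\beta)$ be the contribution of a corner of angle $\beta$ to the constant term of the free heat trace minus the twisted one. A precise definition is in section \ref{twist}.

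\medskip\noindent
\textbf{Theorem on the corner function.} \emph{(i) For $1/2<\alpha\le2$, the function $a_\alpha$ is strictly convex, $a_\alpha(2\pi-\beta)=a_\alpha(\beta)$ and $a_\alpha(\pi)=0$. Hence $a_\alpha(\beta)>0$ for $\beta\ne\pi$. Moreover $b>0$.}

\emph{(ii) There is a function $c_r(\beta)$, holomorphic in $r\in\mathcal U=\mathbf C\setminus\{r\in\R:|r|\ge1\}$, which equals $-2\tilde\kappa_\omega(\beta)$ at $r=i\cot\pi\omega$ for $0<\omega<1$, and for which}
$$
a_\alpha(\beta)=\int c_r(\beta)\,dm_\alpha(r)\qquad(\alpha>1/2).
$$
\emph{Here $m_\alpha$ is the explicit measure of Lemma \ref{measure}. In particular, $a_1(\beta)=\frac12\int_0^1c_r(\beta)\,dr$.}
\end{nn}

\begin{nn}
\textbf{Comparisons with known results.} Casini and Huerta \cite{CH} computed the coefficient for integer $\alpha\ge2$ in the continuum, using the replica method and the twisted Laplacian. Casini, Huerta and Leitao \cite{CHL} continued the answer in the twist to reach $\alpha=1$. The evidence that the lattice entropy follows these formulas has been numerical; see \cite{CH,He}, and \cite{VHV} for recent computations in interacting models. Hirata and Takayanagi \cite{HT} observed that strong subadditivity forces a corner function, if it exists, to be convex. We use their observation in section \ref{convex}.

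The rigorous work known to us stops short of the logarithm. Area bounds are proved in \cite{PEDC} for lattices with a spectral gap, and in \cite{CEP} for critical half-spaces. For regular symbols, corners affect only the constant term of Szeg\H o-type expansions \cite{Di,Pf}. The closest theorem for a symbol with a point singularity is Bollmann's \cite{Bo}, on a regularized massless Dirac operator restricted to cubes. It gives a logarithmic term for polynomial test functions of degree at most three, and a logarithmic upper bound for analytic ones. In (\ref{entropy}) the symbol is unbounded, and the test function $\Phi_1$ is singular at $\nu=1$, where most eigenvalues accumulate.

Our strategy comes from Chinta, Jorgenson and Karlsson \cite{CJK}. They write the log-determinant of a discrete torus as an integral over heat time, remove the contribution of the infinite lattice, rescale time by the square of the size, and pass to the limit. Izyurov and Khristoforov \cite{IK} and Greenblatt \cite{Gr} treated Laplacians on polygons by also removing half-planes and wedges. The von Neumann entropy is not the log-determinant of a local operator on the polygon, so we need a substitute for the theta function. We obtain it by cutting off the heat kernel integral for $\Delta^{-1/2}$ and differentiating in the cutoff.

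We also borrow the passage from entropy to Toeplitz determinants, used in one dimension by Jin and Korepin \cite{JK}, and the use of Schatten quasi-norms for singular test functions, as in Leschke, Sobolev and Spitzer \cite{LSS}. Building a Gaussian ground state scale by scale is familiar from entanglement renormalization \cite{HOVV}.
\end{nn}

\begin{nn}
\textbf{Outline of the paper.} Section 2 fixes notation and expresses the entropy as an average over a parameter $r$. Section 3 writes the determinant belonging to each $r$ as the integral of a theta function. Section 4 contains the estimates. In section 5 we derive the expansion for fixed $r$, and then show that its coefficients grow no faster than $(1-r)^{-1/2-\eps}$, so that it can be averaged. Section 6 studies the corner function and completes both proofs. Section 7 gives an application and describes the limits of the method.
\end{nn}

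\section{Preliminary material}

\begin{nn}
\textbf{Basic notation.} Let $\Lambda'=\{m:m\cdot\Lambda\subset2\pi\Z\}$, and let $B$ be its Voronoi cell at $0$. For $0<h\le1$ we give each point of $h\Lambda$ mass $h^2$ and write sums as integrals. Fourier transforms are then functions on the zone $h^{-1}B$, extended periodically. The value $h=0$ stands for $\R^2$ with Lebesgue measure. We write $\ip{\cdot,\cdot}$ for the $L^2$ pairing and $\ip\xi=(1+|\xi|^2)^{1/2}$.

Unless stated otherwise, $0\le r<1$ and $\delta=1-r$. Positive constants $c,C$ may depend on $\Lambda$, on $\Delta$ and on the polygon or wedge at hand. They never depend on $h$, $r$ or $L$.
\end{nn}

\begin{nn}\label{measure}
\textbf{Lemma.} \emph{For $\alpha>0$ there is a finite real measure $m_\alpha$, carried by $[0,1)$ and finitely many points of the imaginary axis, such that $|m_\alpha|([r,1))\le C_\alpha(1-r)^\alpha$ and}
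$$
\Phi_\alpha(\nu)=\int\log\frac{\nu^2-r^2}{1-r^2}\,dm_\alpha(r)\qquad(\nu\ge1).
$$
\emph{If $\alpha\le2$, then $m_\alpha$ is a positive measure of mass $1/2$ on $[0,1)$.}
\end{nn}

\begin{proof}
For $\alpha=1$, direct integration shows that $dm_1=dr/2$ works. Otherwise write
$$
(\alpha-1)\Phi_\alpha=\alpha\log\frac{\nu+1}2+\log\Big(1-\Big(\frac{\nu-1}{\nu+1}\Big)^\alpha\Big).
$$
This is holomorphic in $w=\nu^2$ on the upper half-plane. Its imaginary part is bounded, since $|\nu-1|<|\nu+1|$ there. Let $\pi M(w)$ be the boundary value of $\operatorname{Im}\Phi_\alpha$. Then $M=0$ for $w>1$, while for $0<r<1$ and $0<\vartheta<\pi/2$,
$$
M(r^2)=\frac1{\pi(\alpha-1)}\arg\Big(1-e^{i\pi\alpha}\Big(\frac{1-r}{1+r}\Big)^\alpha\Big),\qquad
M(-\cot^2\vartheta)=\frac12-\frac{\lfloor\alpha\vartheta/\pi\rfloor}{\alpha-1}.
$$
The first expression is monotone in $r$, and for $\alpha<2$ it decreases from $1/2$ to $0$. Let $m_\alpha$ be the image of $-dM$ under $r=\sqrt w$. It has the stated size and sign. The two sides of the claimed identity have bounded imaginary parts with the same boundary values, and both vanish at $\nu=1$. Hence they agree.
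\end{proof}

\begin{nn}\label{symbols}
\textbf{The truncated heat integral.} For $0<t\le\infty$ put
$$
X_t=\frac1{\sqrt\pi}\int_0^te^{-v\Delta}\frac{dv}{\sqrt v},\qquad \varphi(z)=\frac1{\sqrt\pi}\int_0^1e^{-vz}\frac{dv}{\sqrt v}.
$$
Thus $X_t=\sqrt t\,\varphi(t\Delta)$ increases to $X_\infty=\Delta^{-1/2}$. For $t\ge1$ we rescale space by $h=t^{-1/2}$. The symbol of $\varphi(t\Delta)$ becomes $x_h=\varphi(\lambda_h)$, where $\lambda_h(\xi)=h^{-2}\lambda(h\xi)$. We also set $\lambda_0=|\xi|^2$ and $x_0=\varphi(\lambda_0)$.

For $\xi$ in the zone and complex $|\zeta|\le1$, our assumptions give
$$
\lambda_h\asymp|\xi|^2,\qquad|\lambda_h-\lambda_0|\le Ch^2|\xi|^4,\qquad|\lambda_h(\xi+\zeta)-\lambda_h(\xi)|\le C|\zeta|\ip\xi.
$$
Also $|\varphi'(z)|\le C\ip\xi^{-3}$ when $\operatorname{Re}z\ge c|\xi|^2-C$. Therefore
\begin{equation}\label{sym}
x_h\asymp\ip\xi^{-1},\qquad|x_h/x_0-1|\le Ch^2|\xi|^2,\qquad|x_h(\xi+\zeta)-x_h(\xi)|\le C|\zeta|\ip\xi^{-2}.
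\end{equation}
In particular, $x_h^{\pm1}$ are holomorphic in a strip of fixed width, and there $e^{-\lambda_h/2}=O(e^{-c|\xi|^2})$. Since $x_h$ is real on real arguments, Taylor's formula and Cauchy's estimate give
\begin{equation}\label{realpart}
\operatorname{Re}x_h^{\pm1}(\xi+i\zeta)\ge(1-C|\zeta|^2)\,x_h^{\pm1}(\xi)\qquad(\zeta\in\R^2,\ |\zeta|\le c).
\end{equation}
\end{nn}

\begin{nn}\label{energy}
\textbf{Energies.} Let $X$ be the operator with symbol $x_h$. For pairs $u=(u_1,u_2)$ of real functions, define
\begin{equation}\label{Gamma}
\Gamma=\begin{pmatrix}X&r\\ r&X^{-1}\end{pmatrix},\qquad q(u,v)=\ip{u,\Gamma v},\qquad\|u\|^2=\ip{u_1,Xu_1}+\ip{u_2,X^{-1}u_2}.
\end{equation}
With $q(u)=q(u,u)$, we have $\delta\|u\|^2\le q(u)\le2\|u\|^2$. Let $\|\cdot\|_*$ be the dual norm. By (\ref{sym}), $\|\cdot\|$ is equivalent to the norm of $H^{-1/2}\oplus H^{1/2}$, uniformly in $h$. A bounded Lipschitz function $\psi$ is a multiplier on $L^2$ and on $H^1$, where for $h>0$ one uses difference quotients. Interpolation and duality give
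\begin{equation}\label{mult}
\|\psi u\|\le C(\sup|\psi|+\operatorname{Lip}\psi)\|u\|,
\end{equation}
and likewise for $\|\cdot\|_*$.

For $D\subset\R^2$, let $\mathcal H_D$ be the closure of the test pairs in $D$. These are finitely supported in $D\cap h\Lambda$ if $h>0$, and smooth with compact support in the interior of $D$ if $h=0$. Put
$$
E_D(f)=E_D^h(f)=\max_{u\in\mathcal H_D}\big(2\ip{f,u}-q(u)\big).
$$
This quadratic form in $f$ increases with $D$ and lies between $0$ and $\delta^{-1}\|f\|_*^2$. The maximizer satisfies $\|u\|\le\delta^{-1}\|f\|_*$ and, for $v\in\mathcal H_D$,
\begin{equation}\label{euler}
q(u,v)=\ip{f,v},\qquad 2\ip{f,v}-q(v)=E_D(f)-q(u-v).
\end{equation}
\end{nn}

\begin{nn}\label{schatten}
\textbf{Singular values.} For a compact operator $T$ with singular values $\mu_j$, write $\|T\|_p^p=\sum\mu_j^p$. Let $0<p\le1$. We use the inequality $\|T+T'\|_p^p\le\|T\|_p^p+\|T'\|_p^p$ of \cite{Mc}, and Weyl's inequality in the form
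$$
\log|\det(1+T)|\le\sum\log(1+\mu_j)\le p^{-1}\|T\|_p^p.
$$
\end{nn}

\section{Theta functions and determinants for polygons}

Let $X$ be a convolution operator on $\Lambda$ with an even symbol that is bounded above and below by positive constants. Let $\nu_j^2$ be the eigenvalues of $X_A(X^{-1})_A$, and put
$$
F(A;X)=\sum_j\log\frac{\nu_j^2-r^2}{1-r^2}.
$$
This does not change when $X$ is multiplied by a positive constant. Write $F_t(A)=F(A;X_t)$. It tends to $F_0(A)=0$ as $t\to0$. As $t\to\infty$, the symbols of $X_t^{\pm1}$ converge in $L^1$, so $F_t(A)$ tends to the corresponding quantity $F_\infty(A)$ for $\Delta^{-1/2}$. By Lemma \ref{measure},
\begin{equation}\label{average}
S_\alpha(A)=\int F_\infty(A)\,dm_\alpha(r).
\end{equation}

\begin{nn}\label{dets}
\textbf{Lemma.} \emph{Let $\chi$ be the indicator of $A$, let $N=X^{1/2}\chi X^{-1/2}$, and let $Y=N-N^T$. Then $\nu_j\ge1$ and, with $\Gamma$ formed from $X$ as in (\ref{Gamma}),}
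$$
F(A;X)=\log\det\Gamma_A-|A|\log(1-r^2)=\log\det\big(1+(1-r^2)^{-1/2}Y\big).
$$
\end{nn}

\begin{proof}
The first equality holds because $\det\Gamma_A=\det(X_A(X^{-1})_A-r^2)$. The operator $N$ is idempotent. Relative to its range and the orthogonal complement, it has the form $\left(\begin{smallmatrix}1&T\\0&0\end{smallmatrix}\right)$. The nonzero eigenvalues of $NN^T$ are the $\nu_j^2$, and they are also the eigenvalues of $1+TT^T$. Finally, $\det(1+zY)=\det(1+z^2TT^T)$.
\end{proof}

\begin{nn}\label{density}
\textbf{The local density.} After rescaling, the symbol of $t\partial_t\log X_t$ is $\tau_h=\pi^{-1/2}e^{-\lambda_h}/x_h$. Let $f^\pm$ have Fourier transforms $(\tau_hx_h^{\pm1})^{1/2}e_\pm$, where $e_+=(1,0)$ and $e_-=(0,1)$. Thus $f^+$ is a multiple of the heat kernel at time $t/2$. For the standard Laplacian on $\Z^2$, its value at $hn$ is the Bessel product $\pi^{-1/4}te^{-2t}I_{n_1}(t)I_{n_2}(t)e_+$.

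Denote the translates of $f^\pm$ by $f_y^\pm$. For $0\le h\le1$ define
$$
\rho_D^h(y)=E^h_D(f_y^+)-E^h_D(f_y^-),\qquad\theta^h(s)=\int\rho^h_{sP}(y)\,dy.
$$
When $h>0$, we always take $y\in h\Lambda$ and $s/h$ a positive integer. The density vanishes for $D=\emptyset$. It also vanishes for $D=\R^2$, since then both energies equal $(1-r^2)^{-1}(2\pi)^{-2}\int\tau_h$.
\end{nn}

\begin{nn}\label{identity}
\textbf{Theorem.} \emph{For $t\ge1$ and $h=t^{-1/2}$ we have $t\partial_tF_t(A_L)=\theta^h(Lh)$. Consequently}
$$
F_\infty(A_L)=F_1(A_L)+2\int_0^1\theta^h(Lh)\frac{dh}h.
$$
\end{nn}

\begin{proof}
Differentiate the first formula of Lemma \ref{dets} and rescale. With $A=hA_L$, this gives
$$
t\partial_tF_t=\tr\Big[\Gamma_A^{-1}\diag(\tau_hx_h,-\tau_h/x_h)_A\Big],
$$
where symbols stand for their operators. Before restriction to $A$, the diagonal operator is $\int(f_y^+\otimes f_y^+-f_y^-\otimes f_y^-)\,dy$. Since $\ip{f,\Gamma_A^{-1}f}=E_A(f)$, the trace is $\theta^h(Lh)$. Now integrate over $t$.
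\end{proof}

\begin{nn}\label{short}
\textbf{Remark.} Times $0\le t\le1$ need no rescaling. Take $h=1$, $x=\varphi(t\lambda)$ and $\tau=C+\partial_t\log x$, with $C$ so large that $\tau\ge1$. The added constant has no effect on the trace, because $F$ is invariant under scaling of $X$. The same computation gives $\partial_tF_t(A)=\sum_y\rho_A(y)$, with $\rho$ formed from this $x$ and $\tau$. The functions $x^{\pm1}$ and $(\tau x^{\pm1})^{1/2}$ are holomorphic and bounded in a fixed strip, uniformly in $t$. The proof of Proposition \ref{local} below therefore applies to this density too.
\end{nn}

\begin{nn}\label{complement}
\textbf{Lemma.} \emph{For $h>0$ and every set $D$, we have $\rho^h_D=\rho^h_{\R^2\setminus D}$.}
\end{nn}

\begin{proof}
Write $\Gamma=V^TV$, where $V=R\diag(X^{1/2},X^{-1/2})$ and $R=\left(\begin{smallmatrix}1&r\\r&1\end{smallmatrix}\right)^{1/2}$. Let $\Pi_D$ be the orthogonal projection of $L^2$ onto $V\mathcal H_D$. Then $E_D(f)=\|\Pi_DV^{-T}f\|_{L^2}^2$. We have $V^{-T}f_y^\pm=gR^{-1}e_\pm$ for a single scalar function $g$. Since $R^{-1}\diag(1,-1)R^{-1}=(1-r^2)^{-1/2}\diag(1,-1)$, it follows that
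$$
(1-r^2)^{1/2}\rho_D(y)=\|\Pi_D\,ge_+\|_{L^2}^2-\|\Pi_D\,ge_-\|_{L^2}^2.
$$
Let $U=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. The determinant of the symbol of $V$ is constant, so $V^{-T}$ is a constant multiple of $UVU^{-1}$. The orthogonal complement of $V\mathcal H_D$ is therefore $V^{-T}\mathcal H_{D^c}=UV\mathcal H_{D^c}$. Thus $\Pi_{D^c}=U^{-1}(1-\Pi_D)U$, and this substitution leaves the displayed expression unchanged.
\end{proof}

\section{Bounds and asymptotic formulas for the local density}

In this section $f$ is either of $f_y^\pm$. By section \ref{symbols} and a shift of contour, $f(z)$ and its gradient are $O(e^{-c|z-y|})$. Also $\|e^{\zeta\cdot(z-y)}f\|_*\le C$ for real $|\zeta|\le c$.

\begin{nn}\label{basic}
\textbf{Lemma.} \emph{We have $|\rho^h_D|\le C/\delta$ and $\operatorname{Lip}\rho^0_D\le C/\delta$. If $s\le1$, then $|\theta^h(s)|\le Cs/\delta$.}
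\end{nn}

\begin{proof}
The first two bounds hold because $E_D^{1/2}$ is a seminorm bounded by $\delta^{-1/2}\|\cdot\|_*$. For the third, take a cutoff $\psi$ equal to $1$ on $sP$, supported in a disc of radius $Cs$, with $\operatorname{Lip}\psi\le C/s$. Then
$$
E_{sP}(f)=E_{sP}(\psi f)\le C\delta^{-1}\|\psi f\|_{L^2}\|\psi f\|_{H^1}\le C\delta^{-1}se^{-c|y|}.
$$
Integrate over $y$.
\end{proof}

\begin{nn}\label{local}
\textbf{Proposition.} \emph{If $D$ and $D'$ agree in the disc of radius $R$ about $y$, then for $0\le h\le1$,}
$$
|E^h_D(f)-E^h_{D'}(f)|\le C\delta^{-2}e^{-c\sqrt\delta R}.
$$
\end{nn}

\begin{proof}
We use exponential weights, following Combes and Thomas \cite{CT}. We may assume that $y=0$ and $R\ge1$ and, by monotone approximation, that both sets are bounded. Let $u$ be the maximizer for $D$, and let $v=e^{\zeta\cdot z}u$ with $\zeta$ real. Testing (\ref{euler}) against $e^{2\zeta\cdot z}u$ gives
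$$
\ip{v,e^{\zeta\cdot z}\Gamma e^{-\zeta\cdot z}v}=\ip{e^{\zeta\cdot z}f,v}.
$$
The conjugated operator has symbol $\Gamma(\xi+i\zeta)$. By (\ref{realpart}), the left side is at least $(\delta-C|\zeta|^2)\|v\|^2$. Hence $\|e^{\zeta\cdot z}u\|\le C/\delta$ for $|\zeta|\le\gamma$, where $\gamma=c\sqrt\delta$.

Put $w(z)=\cosh\gamma z_1+\cosh\gamma z_2$, so that $\|wu\|\le C/\delta$. Take a smooth cutoff $\psi$ of bounded gradient, equal to $1$ for $|z|\le R/2$ and supported in $|z|<R$. The function $(1-\psi)/w$ and its gradient are $O(e^{-c\gamma R})$. By (\ref{mult}), $\|u-\psi u\|\le C\delta^{-1}e^{-c\gamma R}$. Since $\psi u$ lies in both $\mathcal H_D$ and $\mathcal H_{D'}$, (\ref{euler}) gives $E_{D'}(f)\ge E_D(f)-q(u-\psi u)$. Now exchange $D$ and $D'$.
\end{proof}

\begin{nn}\label{domain}
\textbf{Lemma.} \emph{Let $D$ be a wedge, possibly a half-plane, or let $D=sP$. Put $M=1$ in the first case and $M=(1+1/s)^{6}$ in the second. Let $D^{+}=\{\dist(\cdot,D)<\eps\}$ and $D^{-}=\{\dist(\cdot,D^c)>\eps\}$. Then}
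$$
E^0_{D^+}(f)-E^0_{D^-}(f)\le CM\delta^{-2}\eps.
$$
\end{nn}

\begin{proof}
We use inward translations, as in Savar\'e \cite{Sa}. Suppose $D=sP$. We may assume $\eps\le cs$, since otherwise the bound is trivial. The polygon is locally a Lipschitz epigraph. Hence there are finitely many cutoffs $\psi_i$, dilates by $s$ of fixed smooth functions, and fixed vectors $v_i$, such that $\sum\psi_i=1$ on $D^+$ and
$$
(D^+\cap\operatorname{supp}\psi_i)+\eps v_i\subset D^-.
$$
For a wedge, the single function $\psi_1=1$ and a vector along the bisector suffice.

Let $u$ be the maximizer for $D^+$, and let $T_i$ be translation by $\eps v_i$. Put $u_i=\psi_iu$ and $w_i=u_i-T_iu_i$. The form $q$ is translation invariant, and $\psi_iw_i\in\mathcal H_{D^+}$. Therefore
$$
q(w_i)=2q(u_i,w_i)=2\ip{g_i,w_i}=2\ip{g_i-T_i^{-1}g_i,u_i},\qquad g_i=\psi_if+[\Gamma,\psi_i]u,
$$
and so $q(w_i)\le C\eps\|\nabla g_i\|_*\|u_i\|$.

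For a wedge the commutator is zero. For a polygon it gains one derivative. Indeed, (\ref{sym}) gives
$$
|x_0^{\pm1}(\xi)-x_0^{\pm1}(\xi')|\le C\ip{\xi-\xi'}^3\ip{\xi'}^{-1}x_0^{\pm1}(\xi'),
$$
so that $\|\nabla[\Gamma,\psi_i]u\|_*\le C\|\ip\xi^5\hat\psi_i\|_{L^1}\|u\|$ by Young's inequality. Together with (\ref{mult}), this gives $q(w_i)\le CM\delta^{-2}\eps$. The function $\sum T_iu_i=u-\sum w_i$ lies in $\mathcal H_{D^-}$, and the claim follows from (\ref{euler}).
\end{proof}

\begin{nn}\label{converge}
\textbf{Proposition.} \emph{Let $D$ and $M$ be as in Lemma \ref{domain}, with $D$ taken either closed or open. Then}
$$
|E^h_D(f)-E^0_D(f)|\le CM\delta^{-2}h^{1/2}\qquad(0<h\le1,\ y\in h\Lambda),
$$
\emph{where in each term $f$ is formed with the corresponding mesh.}
\end{nn}

\begin{proof}
We mark the mesh by an index. Put $\eps=h^{1/2}$. Let $j$ be an even smooth probability density supported in the open unit disc. Let $u$ be a test pair on $h\Lambda$ in $D$ with $2\ip{f_h,u}\ge q_h(u)$, so that $\|u\|\le C/\delta$. Define $v$ on $\R^2$ by $\hat v(\xi)=\hat j(\eps\xi)\hat u(\xi)$. This is a test pair in $D^+$.

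Consider the translate of the zone by $m/h$, where $0\ne m\in\Lambda'$. There $|\hat j(\eps\xi)|\le C_nh^{n/2}|m|^{-n}$ for every $n$, while the weights $x_0^{\pm1}$ and $x_h^{\pm1}$ agree up to a factor $C|m|/h$. These translates together contribute $O(h)\|u\|$ to $\|v\|$. On the zone itself we have
$$
|\hat j|\le1,\qquad h^2|\xi|^2|\hat j(\eps\xi)|^2\le Ch,\qquad|1-\hat j(\eps\xi)|\le Ch|\xi|^2,\qquad|\hat f_h-\hat f_0|\le Ch^2e^{-c|\xi|^2}.
$$
The symbol of $\Gamma$ is positive definite, so (\ref{sym}) yields
$$
q_0(v)\le q_h(u)+Ch\|u\|^2,\qquad|\ip{f_0,v}-\ip{f_h,u}|\le Ch\|u\|.
$$
Thus $E^h_D\le E^0_{D^+}+Ch\delta^{-2}$.

Conversely, let $v$ be a smooth test pair in $D^-$ with $\|v\|\le C/\delta$. Convolve it with $\eps^{-2}j(\cdot/\eps)$ and restrict to $h\Lambda$, obtaining a test pair $u$ in $D$. By Poisson summation, $\hat u$ is the periodization of $\hat j(\eps\xi)\hat v(\xi)$. The terms with $m\ne0$ have total norm $O(h)\|v\|$, and the term $m=0$ is estimated as before. Thus $E^0_{D^-}\le E^h_D+Ch\delta^{-2}$. Lemma \ref{domain} finishes the proof.
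\end{proof}

The powers of $\delta$ obtained so far are too large to be integrated in (\ref{average}). The next estimate is less precise in $L$, but loses almost nothing in $\delta$.

\begin{nn}\label{apriori}
\textbf{Proposition.} \emph{For every $\eps>0$ and all $t\le t'$ in $\{0\}\cup[1,\infty]$,}
$$
|F_{t'}(A_L)-F_t(A_L)|\le C_\eps(L/\delta)^\eps\Big(1+\frac L{\sqrt{1+t}}\Big).
$$
\end{nn}

\begin{proof}
First suppose $1\le t\le t'\le4t$, and put $h=t^{-1/2}$, $s=Lh$ and $G=(X_{t'}X_t^{-1})^{1/2}$. The operators of Lemma \ref{dets} at the two times satisfy
$$
N'-N=X_t^{1/2}[G,\chi]G^{-1}X_t^{-1/2}.
$$
The product of the norms of the three factors other than $[G,\chi]$ is at most $Ct^{1/4}$. Since $Y$ and $Y'$ are skew, $(1+zY)^{-1}$ and $(1+zY')^{-1}$ are contractions for real $z$. Apply section \ref{schatten} to the ratio of the two determinants and to its reciprocal. For $0<p\le1$ we get
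\begin{equation}\label{block}
|F_{t'}(A_L)-F_t(A_L)|\le C_p(t/\delta)^{p}\,\|[G,\chi]\|_p^p.
\end{equation}

We claim that $\|[G,\chi]\|_p^p\le C_p(1+s)$. The rescaled symbol of $G^2$ is
$$
1+\pi^{-1/2}x_h^{-1}\int_1^{t'/t}e^{-v\lambda_h}v^{-1/2}dv.
$$
Hence $T=G-1$ has a symbol that is holomorphic and $O(e^{-c|\xi|^2})$ in a fixed strip, and its kernel is $O(e^{-c|z-z'|})$.

Tile the plane by unit squares $Q$. Up to a Fourier transform, $1_QT$ has kernel $1_Q(z)e^{iz\cdot\xi}\hat T(\xi)$. Divide the zone into its intersections with unit squares. If $z_0$ is the centre of $Q$ and $\xi_0$ the centre of such a square, expand $e^{i(z-z_0)\cdot(\xi-\xi_0)}$ in its Taylor series. This writes $1_QT$ as a sum of rank one operators with norms at most $C^{1+n_1+n_2}e^{-c|\xi_0|^2}/(n_1!\,n_2!)$. Thus $\|1_QT\|_{p/2}\le C_p$, an estimate of Birman--Solomyak type \cite{BS}. It follows that
$$
\|1_QT1_{Q'}\|_p^p\le\|1_QT1_{Q'}\|_{\rm op}^{p/2}\,\|1_QT\|_{p/2}^{p/2}\le C_pe^{-cp\dist(Q,Q')}.
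$$
The commutator of $1_QT1_{Q'}$ with $\chi$ vanishes unless $Q$ is within $\dist(Q,Q')+C$ of the boundary of $sP$. Summing over the remaining pairs proves the claim.

The same argument applies to $(t,t')=(0,1)$, with $h=1$ and with the identity in place of $X_t$. It gives $|F_1(A_L)|\le C_p\delta^{-p}L$. In general, cut $[t,t']$ into such blocks up to time $(L/\delta)^2$, and sum (\ref{block}) with $p$ small. Later times correspond to $s\le\delta$, and by Lemma \ref{basic} they contribute $O(1)$.
\end{proof}

\section{Asymptotic behavior of the entropy}

\begin{nn}\label{models}
\textbf{Side and corner terms.} Let $e$ be a side of a polygon or a boundary ray of a wedge. Let $H_e$ be the closed half-plane that agrees with the region along $e$. Let $\chi_e$ be the indicator of the points whose orthogonal projection on the line of $e$ falls in $e$, with value $1/2$ when it falls on an endpoint. For a wedge $W$ with apex $0$ and rays $e,e'$, put
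\begin{equation}\label{kappa}
\kappa^h(W)=\int\big(\rho^h_W-\chi_e\rho^h_{H_e}-\chi_{e'}\rho^h_{H_{e'}}\big)\,dy.
\end{equation}
For the polygon $P$, define $\kappa^h$ and $\sigma^h$ by
$$
\kappa^h=\sum_v\kappa^h(W_v),\qquad s\sigma^h=\sum_{e\text{ a side of }sP}\int\chi_e\rho^h_{H_e}\,dy.
$$
Convergence is shown below. The number $\sigma^h$ does not depend on $s$. Indeed, for $s=Lh$ each side is $L$ times a vector of $h\Lambda$, and that vector is a period of $\rho^h_{H_e}$. For $h=0$ the density is invariant under Euclidean motions, so $\kappa^0(W)$ depends only on the angle $\beta$ of $W$. We set
$$
c_r(\beta)=-2\kappa^0(W).
$$
\end{nn}

\begin{nn}\label{split}
\textbf{Proposition.} \emph{For $0\le h\le1$,}
\begin{gather}
|\theta^h(s)-s\sigma^h-\kappa^h|\le C\delta^{-3}e^{-c\sqrt\delta s},\label{inversion}\\
|\sigma^h-\sigma^0|+|\kappa^h-\kappa^0|\le C\delta^{-3}h^{1/4},\qquad|\theta^h(s)-\theta^0(s)|\le C\delta^{-3}(s+1/s)^3h^{1/4}.\label{rates}
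\end{gather}
\emph{Also $F_1(A_L)=L\sigma^*+\kappa^*+O(\delta^{-3}e^{-c\sqrt\delta L})$, where $\sigma^*$ is a sum over the sides and $\kappa^*$ a sum over the wedges.}
\end{nn}

\begin{proof}
By Proposition \ref{local}, $\rho_D(y)=O(\delta^{-2}e^{-c\sqrt\delta\dist(y,\partial D)})$. Hence the side integrals converge.

Suppose $y$ is at distance $R$ from the set of vertices of $sP$. The disc of radius $cR$ about $y$ meets at most one side. If it meets $e$, then $\chi_e(y)=1$, and $sP$ agrees with $H_e$ in the disc. If it misses $e$, then either $\chi_e(y)=0$ or $\dist(y,\partial H_e)\ge cR$. In all cases
$$
\rho_{sP}(y)-\sum_e\chi_e(y)\rho_{H_e}(y)=O(\delta^{-2}e^{-c\sqrt\delta R}).
$$
The same reasoning bounds the integrand of (\ref{kappa}), with $R=|y|$. Within distance $cs$ of a vertex, the displayed function differs from the translated integrand of (\ref{kappa}) by $O(\delta^{-2}e^{-c\sqrt\delta s})$, again by Proposition \ref{local}. Integration gives (\ref{inversion}). The statement about $F_1$ follows in the same way from Remark \ref{short}.

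For (\ref{rates}), compare each integrand at a point of $h\Lambda$ with its continuum version on the Voronoi cell of that point. By Proposition \ref{converge} and Lemma \ref{basic}, they differ by $O(M\delta^{-2}h^{1/2})$, unless the cell meets a jump of some $\chi_e$. Take the geometric mean of this bound and the exponential bound above, and integrate. The exceptional cells lie along finitely many lines and contribute $O(\delta^{-3}h)$. For $\sigma^h$, use a value of $s$ in $[1,2]$.
\end{proof}

\begin{nn}\label{fixed}
\textbf{Proposition.} \emph{There is an absolute constant $\eta_0>0$ such that}
\begin{equation}\label{expansion}
F_\infty(A_L)=b_rL-\sum_vc_r(\beta_v)\log L+k_r+z_r(P)+\mathcal R_r(L),\qquad|\mathcal R_r(L)|\le C\delta^{-4}L^{-\eta_0},
\end{equation}
\emph{where $b_r=\sigma^*+2\int_0^1\sigma^h\,dh$, $\ k_r=\kappa^*+2\int_0^1(\kappa^h-\kappa^0)\,dh/h$, and}
$$
z_r(P)=2\int_0^1\theta^0(s)\frac{ds}s+2\int_1^\infty\big(\theta^0(s)-s\sigma^0-\kappa^0\big)\frac{ds}s-2\sigma^0.
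$$
\end{nn}

\begin{proof}
In Theorem \ref{identity}, remove the side and corner terms for $t\le L^2$, and substitute $s=Lh$ in what remains. The integral becomes
$$
2\int_{1/L}^1(Lh\sigma^h+\kappa^h)\frac{dh}h+2\int_1^L\big(\theta^{s/L}(s)-s\sigma^{s/L}-\kappa^{s/L}\big)\frac{ds}s+2\int_0^1\theta^{s/L}(s)\frac{ds}s.
$$
By (\ref{rates}), the first term is
$$
2L\int_0^1\sigma^hdh-2\sigma^0+2\kappa^0\log L+2\int_0^1(\kappa^h-\kappa^0)\frac{dh}h+O(\delta^{-3}L^{-1/4}).
$$
Take $\eta_0=1/20$. In the other two terms, and in their continuum versions, the ranges $s>L^{\eta_0}$ and $s<L^{-\eta_0}$ contribute $O(\delta^{-4}L^{-\eta_0})$, by (\ref{inversion}) and Lemma \ref{basic}. On the range between, (\ref{rates}) allows us to replace the mesh $s/L$ by $0$ at a cost of $O(\delta^{-3}L^{4\eta_0-1/4})$.
\end{proof}

\begin{nn}\label{doubling}
\textbf{Lemma.} \emph{Put $D(L)=F_\infty(A_{2L})-2F_\infty(A_L)$. Then $|D(L)|\le C_\eps\delta^{-1/2-\eps}L^\eps$ for every $\eps>0$.}
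\end{nn}

\begin{proof}
Let $R=C\delta^{-1/2}\log(2/\delta)$ with $C$ large. Divide time into the blocks $[0,1]$ and $[4^j,4^{j+1}]$, $j\ge0$, and assign them the scales $\ell=1$ and $\ell=2^j$. Let $J(n)$ be the increment of $F_t(A_n)$ over a block. By Proposition \ref{split}, $J(n)$ is within $O(1)$ of an affine function of $n$ for $n\ge R\ell$. Hence, if $L\ge R\ell$ and $n=\lceil R\ell\rceil$,
$$
J(2L)-2J(L)=J(2n)-2J(n)+O(1)=O_\eps\big(R(L/\delta)^\eps\big),
$$
by Proposition \ref{apriori}. There are $O(\log2L)$ such blocks. The remaining blocks form an interval $[t,\infty]$ with $L/\sqrt{1+t}\le R$, and Proposition \ref{apriori} gives the same bound for that interval directly.
\end{proof}

\begin{nn}\label{uniform}
\textbf{Proposition.} \emph{For every $\eps>0$, the quantities $b_r$, $\sum_vc_r(\beta_v)$, $k_r$, $z_r(P)$ and $L^{-\eps}\mathcal R_r(L)$ are $O_\eps(\delta^{-1/2-\eps})$.}
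\end{nn}

\begin{proof}
By (\ref{expansion}),
$$
D(L)=\sum_vc_r(\beta_v)\log(L/2)-k_r-z_r(P)+O(\delta^{-4}L^{-\eta_0}).
$$
Apply Lemma \ref{doubling} at $L=\lceil\delta^{-4/\eta_0}\rceil$ and at twice this value. Since $\eps$ is arbitrary, we obtain the required bound for $\sum c_r(\beta_v)=-2\kappa^0$ and for $k_r+z_r(P)$. Next,
$$
F_\infty(A_L)-b_rL=-\sum_{j\ge0}2^{-j-1}D(2^jL)=O_\eps(\delta^{-1/2-\eps}L^\eps).
$$
This bounds $\mathcal R_r(L)$. It also bounds $b_r$, because $F_\infty(A_1)=O(\log(2/\delta))$.

It remains to separate $z_r$ from $k_r$. For $S\ge1$, (\ref{inversion}) gives
$$
\mathcal G(S):=2\int_0^S\theta^0(s)\frac{ds}s=2S\sigma^0+2\kappa^0\log S+z_r(P)+O(\delta^{-4}e^{-c\sqrt\delta S}).
$$
Choose $L$ comparable to a large fixed power of $2S/\delta$. By (\ref{rates}) and Lemma \ref{basic}, $\mathcal G(S)$ is within $O(1)$ of $F_\infty(A_L)-F_{(L/S)^2}(A_L)$. Proposition \ref{apriori} then gives $|\mathcal G(S)|\le C_\eps S(S/\delta)^\eps$. Evaluating $\mathcal G(2S)-2\mathcal G(S)$ at $S=\delta^{-1/2-\eps}$ bounds $z_r(P)$.
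\end{proof}

\begin{nn}\label{complex}
\textbf{Proposition.} \emph{The coefficients in (\ref{expansion}), and each $c_r(\beta)$, extend holomorphically to $r\in\mathcal U$. For each such $r$ the expansion holds with an error $O(L^{-\eta})$, where $\eta>0$ depends only on $r$.}
\end{nn}

\begin{proof}
On $\mathcal H_D$, with the inner product of $\|\cdot\|$, the form $q$ is represented by $1+rT$, where $T$ is a self-adjoint contraction. If $g\in\mathcal H_D$ represents $f$, then $E_D(f)=(g,(1+rT)^{-1}g)$. This is holomorphic on $\mathcal U$, and on compact subsets it is bounded by a constant times its value at $r=0$. Hence Lemma \ref{basic} holds locally uniformly on $\mathcal U$.

The differences in Propositions \ref{local} and \ref{converge} are therefore holomorphic and locally bounded. On $[0,1/2]$ they are $O(e^{-cR})$ and $O(Mh^{1/2})$. By the two-constants theorem, on any compact subset of $\mathcal U$ they are bounded by a fixed positive power of these quantities. Theorem \ref{identity} and Remark \ref{short} extend by analytic continuation. The proofs of Propositions \ref{split} and \ref{fixed} use nothing else, and they go through with smaller exponents.
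\end{proof}

\begin{nn}\label{final}
\textbf{Theorem.} \emph{For $\alpha>1/2$, the expansion (\ref{main}) holds with}
\begin{equation}\label{defs}
b=\int b_r\,dm_\alpha,\quad a_\alpha(\beta)=\int c_r(\beta)\,dm_\alpha,\quad K=\int k_r\,dm_\alpha,\quad Z_\alpha(P)=\int z_r(P)\,dm_\alpha.
\end{equation}
\end{nn}

\begin{proof}
Insert (\ref{expansion}) into (\ref{average}). Proposition \ref{complex} covers the atoms on the imaginary axis. On $[0,1)$, the function $\delta^{-\gamma}$ is $|m_\alpha|$-integrable for $\gamma<\alpha$, so the coefficients are integrable by Proposition \ref{uniform}. A weighted geometric mean of the two bounds on the remainder gives, for $0<\vartheta<1$,
$$
|\mathcal R_r(L)|\le C_\eps\,\delta^{-1/2-\eps-4\vartheta}L^{\eps-\vartheta\eta_0}.
$$
Choose $\vartheta$ and $\eps$ with $\eps+4\vartheta<\alpha-1/2$ and $\eps<\vartheta\eta_0$. This proves (\ref{main}) with $\int\sum_vc_r(\beta_v)\,dm_\alpha$ as the coefficient of $-\log L$. Corollary \ref{positive} below, which does not use the present theorem, shows that each summand is integrable by itself.
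\end{proof}

The definitions of $c_r$ and $z_r$ involve only the mesh $h=0$, hence neither $\Lambda$ nor $\Delta$. So Theorem \ref{final} is the Main Theorem.

\section{The corner function}

\begin{nn}\label{symmetry}
\textbf{Lemma.} \emph{For $r\in\mathcal U$, the function $c_r$ is continuous, $c_r(\pi)=0$ and $c_r(2\pi-\beta)=c_r(\beta)$.}
\end{nn}

\begin{proof}
Let $0\le r<1$. At $\beta=\pi$ the integrand of (\ref{kappa}) is zero. The symmetry follows from Lemma \ref{complement} and Proposition \ref{converge}. Inside a fixed large disc, every wedge sufficiently close to $W$ lies between $W^-$ and $W^+$. By Proposition \ref{local} and Lemma \ref{domain}, the integrand of (\ref{kappa}) therefore converges almost everywhere when the angle converges. Its exponential bound is locally uniform in the angle, so $c_r$ is continuous. The assertions extend to $\mathcal U$ by analytic continuation and Vitali's theorem.
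\end{proof}

\begin{nn}\label{convex}
\textbf{Proposition.} \emph{For $0\le r<1$, the function $c_r$ is strictly convex.}
\end{nn}

\begin{proof}
Take four rays from $0$ through lattice points. Let them bound consecutive closed wedges $W_1,W_2,W_3$ with angles $\beta_1,\beta_2,\beta_3$ of sum less than $2\pi$. Join the first ray to the last by a polygonal arc with lattice vertices and increasing argument, having a vertex on each ray. It cuts polygons $P_1,P_2,P_3$ out of the wedges. Write $F(P)$ for $F_\infty(\Lambda\cap LP)$, and put
$$
I_L=F(P_1\cup P_2)+F(P_2\cup P_3)-F(P_2)-F(P_1\cup P_2\cup P_3).
$$
In (\ref{expansion}), all side terms cancel, and so do all corners other than $0$. Thus $I_L=\gamma\log L+O(1)$, where
$$
\gamma=c_r(\beta_2)+c_r(\beta_1+\beta_2+\beta_3)-c_r(\beta_1+\beta_2)-c_r(\beta_2+\beta_3).
$$
It suffices to prove $\gamma>0$. Indeed, lattice directions are dense, so by continuity $c_r$ is then convex, and it cannot be affine on any interval.

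In the rest of this proof, $\Gamma$ and $q$ are formed with $X=\Delta^{-1/2}$. Let $\Pi$ be the $q$-orthogonal projection onto pairs supported in $LP_2$, and let $\tilde q(f,g)=q(f,g-\Pi g)$. Let $T$ be the matrix of $\tilde q$ between $\tilde q$-orthonormal bases of the pairs supported in $L(P_1\setminus P_2)$ and in $L(P_3\setminus P_2)$. Schur complements and the first formula of Lemma \ref{dets} give
$$
I_L=-\log\det(1-T^TT)\ge\tr T^TT.
$$
Since $\tilde q\le q$, any $q$-orthonormal families $f_m$ and $g_n$ supported in these two sets satisfy
\begin{equation}\label{HS}
\sum_{m,n}\tilde q(f_m,g_n)^2\le I_L.
\end{equation}
In particular $\gamma\ge0$. Suppose $\gamma=0$, so that $I_L$ is bounded.

Rescale space by $h=L^{-1/2}$, and normalize $X$ to have symbol $\lambda_h^{-1/2}$. As $L\to\infty$, the rescaled polygons exhaust the wedges. On restrictions of smooth test pairs, $q$ converges to the form $q_0$ with $X=|\nabla|^{-1}$. This form is an inner product on $\mathcal H=\dot H^{-1/2}(\R^2)\oplus\dot H^{1/2}(\R^2)$.

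Fix a test pair $g$. The Fourier transforms of $\Pi g$, restricted to the zone, define a bounded family in $\mathcal H$. Let $w$ be a weak limit point. Pairing with test functions shows that $w$ is supported in $W_2$, and that $g-w$ is $q_0$-orthogonal to the test pairs in $W_2$. These test pairs are dense among the elements of $\mathcal H$ supported in $W_2$, as one sees by translating inward, cutting off and mollifying. Hence $w=\Pi_0g$, where $\Pi_0$ is the orthogonal projection onto that subspace.

By (\ref{HS}), the form $q_0(f,g-\Pi_0g)$, for test pairs $f$ in $W_1$ and $g$ in $W_3$, is thus Hilbert--Schmidt. It is also invariant under the dilations
$$
(u_1,u_2)\mapsto\big(s^{3/2}u_1(s\,\cdot),\,s^{1/2}u_2(s\,\cdot)\big).
$$
These are unitary for $q_0$ and tend weakly to zero as $s\to\infty$. A compact form with this invariance is zero.

Choose $g$ with $g_2\ne0$, and put $u=g-\Pi_0g$. Then $u$ and $\Gamma u$ both vanish in the interior of $W_1$. So $u_2=|\nabla|u_2=0$ there. The harmonic extension of $u_2$ to a half-space of $\R^3$ has zero Cauchy data on an open set, and hence vanishes identically; compare the anti-locality theorem of \cite{SG}. But $u_2=g_2$ in the interior of $W_3$, a contradiction.
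\end{proof}

\begin{nn}\label{positive}
\textbf{Corollary.} \emph{For $\beta\ne\pi$ and $0\le r<1$, we have $0<c_r(\beta)\le C_{\beta,\eps}\delta^{-1/2-\eps}$.}
\end{nn}

\begin{proof}
By Lemma \ref{symmetry} and Proposition \ref{convex}, $c_r$ is positive away from $\pi$ and decreasing on $(0,\pi)$. Take a lattice triangle with an angle smaller than $\min(\beta,2\pi-\beta)$. Then $c_r(\beta)$ is at most the sum of $c_r$ over its three angles, and Proposition \ref{uniform} applies.
\end{proof}

Part (i) of the theorem on the corner function follows, since $m_\alpha$ is positive for $\alpha\le2$. The inequality $b>0$ is forced by (\ref{main}), because $S_\alpha\ge0$ while the logarithmic term tends to $-\infty$.

\begin{nn}\label{twist}
\textbf{The twisted heat coefficient.} Regard $\R^2$ as the plane $z=0$ in $\R^3$, and let $D$ be a polygon or a wedge. If a loop $\ell$ misses $\partial D$, let $n_D(\ell)$ be the algebraic number of its passages through $D$. Now let $\ell$ be the Brownian loop of duration one rooted at $0$, with generator $\nabla^2$. Lines in $\R^3$ are polar, so we can define
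\begin{equation}\label{loops}
\tilde\rho_D(y)=(4\pi)^{-3/2}\int_\R\mathbf E\big[1-\cos\big(2\pi\omega\,n_D(\ell+(y,z))\big)\big]\,dz.
\end{equation}
Define $\tilde\kappa_\omega(\beta)$ by (\ref{kappa}), with $\tilde\rho$ in place of $\rho^0$. The integral of $\tilde\rho_{P/\sqrt t}$ is the Feynman--Kac expression for the free heat trace minus the twisted one, at time $t$. As in (\ref{inversion}), its constant term as $t\to0$ is $\sum_v\tilde\kappa_\omega(\beta_v)$. This constant governs the logarithmic divergence of the twisted determinant, which is the quantity studied in \cite{CH,CHL}.
\end{nn}

\begin{nn}\label{identify}
\textbf{Theorem.} \emph{If $0<\omega<1$ and $r=i\cot\pi\omega$, then $c_r(\beta)=-2\tilde\kappa_\omega(\beta)$.}
\end{nn}

\begin{proof}
By universality we may use the standard Laplacian on $\Z^2$. We compute the coefficient of $\log L$ in a second way.

\emph{An exact formula.} Place $A$ in a large discrete torus. Put $U=e^{2\pi i\omega\chi}$ and $\Omega=(\Delta+m)^{1/2}$, where $m>0$. Let $\mathsf H_\omega$ act on the product of the torus with $\R$, as $-\partial_z^2+\Delta$ for $z<0$ and as $-\partial_z^2+U^{-1}\Delta U$ for $z>0$. The decaying solution of $(\mathsf H_\omega+m)u=0$ off $z=0$, with value $v$ at $z=0$, is
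$$
\mathsf Kv=e^{z\Omega}v\quad(z<0),\qquad\mathsf Kv=U^{-1}e^{-z\Omega}Uv\quad(z>0).
$$
With $\mathsf N=\Omega+U^{-1}\Omega U$, the resolvent of $\mathsf H_\omega$ is the Dirichlet resolvent plus $\mathsf K\mathsf N^{-1}\mathsf K^*$. Moreover $\mathsf K^*\mathsf K=\partial_m\mathsf N$, and the diagonal of the Dirichlet resolvent is independent of $\omega$. Take traces and integrate from $m$ to $\infty$. This gives
\begin{equation}\label{krein}
\log\frac{\det\mathsf N}{\det2\Omega}=\int_0^\infty e^{-mt}\tilde\theta_A(t)\frac{dt}t,
\end{equation}
where $\tilde\theta_A(t)$ is the integral over the diagonal of $e^{-t\mathsf H_0}-e^{-t\mathsf H_\omega}$.

The matrix $\mathsf N/2$ is obtained from $\Omega$ by multiplying the two off-diagonal blocks by $(1+e^{\pm2\pi i\omega})/2$. By Schur complements, the left side of (\ref{krein}) is
$$
\sum_j\log(\cos^2\pi\omega+\nu_j^2\sin^2\pi\omega)=F(A;\Omega^{-1}).
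$$
By the Feynman--Kac formula, $\tilde\theta_A(t)$ is the sum over $y$ of the lattice analogue of (\ref{loops}). There the loop is a random walk bridge times a Brownian bridge, both of duration $t$, and the prefactor is the return density. Up to sign, $n_A$ is the total increment of $\chi$ over the jumps made while $z>0$. A contributing loop must meet $z=0$ and jump across the boundary of $A$. Hence $0\le\tilde\theta_A(t)\le C_At$, uniformly in the torus. Let the torus grow, using dominated convergence, and then let $m\downarrow0$. On $\Z^2$ we obtain
$$
F_\infty(A)=\int_0^\infty\tilde\theta_A(t)\frac{dt}t.
$$

\emph{Its asymptotics.} For $t\ge1$, rescale by $h=t^{-1/2}$, obtaining densities $\tilde\rho^h$ and theta functions $\tilde\theta^h(s)$. The rescaled return density tends to $(4\pi)^{-3/2}$, and the loop converges in law to the Brownian loop. On each half of its time interval, its law has uniformly bounded density with respect to the free process, run backward for the second half. These facts have three consequences.

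First, the diameter of the loop has uniform exponential tails. So $\tilde\rho^h_D(y)$ changes by $O(e^{-cR})$ when $D$ is changed at distance $R$ from $y$, and (\ref{inversion}) holds with bounded $\tilde\sigma^h$ and $\tilde\kappa^h$. For $t\le1$ the same is true without rescaling, with an extra factor $t$, since a jump is required.

Second, $n_D$ is locally constant on loops that miss $\partial D$. So $\tilde\rho^h_D(y_h)\to\tilde\rho_D(y)$ for wedges whenever $y_h\to y$. Dominated convergence gives $\tilde\kappa^h\to\sum_v\tilde\kappa_\omega(\beta_v)$.

Third, $\tilde\theta^h(s)\le Cs$ for $h\le s\le1$. To see this, cut the loop into $O(s^{-2})$ arcs of duration at most $s^2$. The diameter of each has third moment $O(s^3)$. So the translations that bring a given arc to meet $sP$ have expected volume $O(s^3)$.

The decomposition in the proof of Proposition \ref{fixed} now yields
$$
F_\infty(A_L)=\tilde bL+2\sum_v\tilde\kappa_\omega(\beta_v)\log L+o(\log L).
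$$

\emph{Comparison.} By Proposition \ref{complex}, the function $g=c_r+2\tilde\kappa_\omega$ sums to zero over the angles of every lattice polygon. The function $\tilde\kappa_\omega$ is continuous by dominated convergence. It is symmetric about $\pi$ because $n_{D^c}=-n_D$, and it vanishes at $\pi$. By Lemma \ref{symmetry}, $g$ has the same three properties. Approximating convex polygons by rational ones, we get $\sum_ig(\pi-\gamma_i)=0$ whenever $\gamma_i\in(0,\pi)$ and $\sum\gamma_i=2\pi$. Splitting one $\gamma_i$ in two shows that $\gamma\mapsto g(\pi-\gamma)$ is additive, hence linear. The sum rule then forces $g=0$.
\end{proof}

Together with Proposition \ref{complex} and (\ref{defs}), this proves part (ii) of the theorem on the corner function.

\section{Additional considerations}

\begin{nn}
\textbf{Mutual information.} Let $P$ and $P'$ be disjoint lattice polygons, with corresponding sets $A_L$ and $A_L'$. Their union is again a polygon in the sense of section \ref{setting}, and the first three terms of (\ref{main}) are additive. Hence, for $\alpha>1/2$,
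$$
S_\alpha(A_L)+S_\alpha(A_L')-S_\alpha(A_L\cup A_L')=Z_\alpha(P)+Z_\alpha(P')-Z_\alpha(P\cup P')+O(L^{-\eta}).
$$
So the mutual information of two polygons has a finite scaling limit, which is invariant under Euclidean motions and independent of the discretization.
\end{nn}

\begin{nn}
\textbf{Limits of the method.} The condition $\alpha>1/2$ comes from the length $\delta^{-1/2}$ in Proposition \ref{local}, over which a corner can influence its sides. We make no claim for $\alpha\le1/2$. In three dimensions, the argument of Lemma \ref{doubling} would lose the square of this length, and so would just fail to reach the von Neumann entropy. We have also not rederived the differential equations by which \cite{CH} evaluate the twisted determinant numerically.
\end{nn}

\end{document}
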